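\documentclass[reqno,12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\sO}{\mathcal{O}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}
\title[Darmon points on orbifold surfaces]{Potential density of Darmon points on Fano orbifold surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Campana's potential density conjecture for all smooth Fano orbifold surfaces outside finitely many explicit families on the projective plane. We also prove it for every log Calabi--Yau orbifold surface with an infinite weight, which solves a problem of Hassett and Tschinkel whenever the boundary is non-empty, and for affine orbifold surfaces of Kodaira dimension at most zero. The points obtained are Darmon points.
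\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $X$ be a smooth projective surface over $\overline{\QQ}$. A smooth orbifold structure on $X$ is a divisor with strict normal crossings support of the form
\begin{equation}\label{eqn:Delta}
 \Delta=\sum_i\Bigl(1-\frac1{\omega_i}\Bigr)D_i,\qquad \omega_i\in\ZZ_{\ge2}\cup\{\infty\}.
\end{equation}
A Darmon point is integral with respect to the components of infinite weight, and meets every other $D_i$ with multiplicities divisible by $\omega_i$. For a Campana point the non-zero multiplicities need only be at least $\omega_i$. Campana \cite{Cam11} conjectured that Campana points on a special orbifold become Zariski dense over some ring of $S$-integers. The basic special orbifolds are the Fano ones, where $-(K_X+\Delta)$ is ample, and those of Kodaira dimension zero.

For curves this density goes back to Darmon and Granville \cite{DG95} and Beukers \cite{Beu98}. Results with finite weights in higher dimension concern particular geometries. These include compactifications of vector groups \cite{PSTVA21}, toric pairs \cite{Moe24} and certain orbifold structures on projective space \cite{NS24}. Most recently, Wei \cite{Wei26} obtained weak approximation on $\PP^n$ with $n+3$ hyperplanes, or two quadrics, of weight $2$. On the geometric side, every Fano orbifold carries a free Campana curve by Lehmann and Tanimoto \cite{LT26}.

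If all weights are infinite, the question is about integral points. Complements of anticanonical curves in smooth del Pezzo surfaces were treated by Beukers \cite{Beu95}, Hassett and Tschinkel \cite{HT01} and Coccia \cite{Coc23}. Levin and Yasufuku \cite{LY19} settled complements of plane curves of logarithmic Kodaira dimension at most zero.

\subsection*{Fano orbifolds}
Fano orbifold surfaces have unbounded weights and unbounded Picard rank. Our main result leaves only finitely many families of them. For an orbifold structure on $\PP^2$, its \emph{signature} is the non-decreasing list in which each $\omega_i$ appears $\deg D_i$ times.

\begin{theorem}\label{thm:fano}
Darmon points, and hence Campana points, are potentially dense on every smooth Fano orbifold surface $(X,\Delta)$, except possibly when $X=\PP^2$, each $\omega_i$ is finite and coprime to $\deg D_i$, and the signature is one of the following:
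\begin{enumerate}[label=\emph{(\roman*)}]
 \item $(2,2,2,2,2)$ with $\Delta$ irreducible, or $(2,2,2,3,e)$ with $3\le e\le5$;
 \item $(2,3,5,5)$, $(2,4,4,4)$ or $(3,3,3,3)$;
 \item $(a,b,c,e)$ with $\frac1a+\frac1b+\frac1c<1<\frac1a+\frac1b+\frac1c+\frac1e$.
\end{enumerate}
\end{theorem}

\begin{remark}
In each listed case $\Delta$ is supported on a quartic or a quintic, and all weights are at most $41$. We do not prove the conjecture for these families. They include four lines of weights $2,3,7,41$.
\end{remark}

\subsection*{Rulings and infinite weights}
Theorem~\ref{thm:fano} is deduced from two results which do not require ampleness. In both, $X$ may be singular along the components of infinite weight (Definition~\ref{def:orbifold}).

A \emph{ruling} is a morphism $\pi:X\to C$ onto a smooth projective curve whose general fibre $F$ is $\PP^1$. For a component $\Gamma$ of a fibre let $m_\Gamma$ be its multiplicity and $\omega_\Gamma$ its weight, with $\omega_\Gamma=1$ if $\Gamma$ is not among the $D_i$. Set
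\[
 n_c=\min_{\Gamma\subset\pi^{-1}(c)}m_\Gamma\omega_\Gamma,\qquad
 \chi(\pi)=2-2g(C)-\sum_{c\in C}\Bigl(1-\frac1{n_c}\Bigr).
\]
The $n_c$ are the weights of Campana's orbifold base, so $\chi(\pi)\ge0$ when $(X,\Delta)$ is special. This is the only consequence of specialness that we use.

\begin{theorem}\label{thm:ruled}
Let $(X,\Delta)$ be an orbifold surface with a ruling $\pi$ such that $(K_X+\Delta)\cdot F<0$ and $\chi(\pi)\ge0$. Then its Darmon points are potentially dense.
\end{theorem}

For instance, this applies to $\PP^1\times\PP^1$ with a smooth curve of bidegree $(3,n)$ and weight $2$, for every $n\ge1$.

\begin{theorem}\label{thm:complement}
Let $(X,\Delta)$ be an orbifold surface. Suppose that there is a $\QQ$-divisor $B\ge\Delta$ such that $K_X+B\equiv0$ and $(X,B)$ is log canonical but not klt. Then the Darmon points of $(X,\Delta)$ are potentially dense.
\end{theorem}

Hassett and Tschinkel \cite[Problem~7.1]{HT01} ask whether integral points are potentially dense on a log terminal surface pair $(X,D)$ with $D$ reduced and $K_X+D$ trivial. For $D\ne0$ the answer is yes: apply Theorem~\ref{thm:complement} after minimally resolving the singular points off $D$, with $B$ the crepant pullback of $D$. The case $D=0$, which contains all K3 surfaces, is not addressed here. We also obtain the following extension of the density results in \cite{LY19} mentioned above.

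\begin{theorem}\label{thm:affine}
Let $(X,\Delta)$ be a smooth orbifold surface with $X\setminus\lfloor\Delta\rfloor$ affine. If $\kappa(K_X+\Delta)=0$, or if $\kappa(K_X+\Delta)=-\infty$ and $(X,\Delta)$ is special, then its Darmon points are potentially dense.
\end{theorem}

Two known ideas enter the proofs. The first is descent along the finite covers of a spherical orbifold curve \cite{DG95}, \cite{Beu98}. We carry it out in a family, choosing the cover topologically so that it has a reduced component in every fibre. The second is the use of units to spread integral points from a multisection along a pencil of conics \cite{Beu95}, \cite{HT01}. To find the multisection we use the canonical bundle formula to bound the discriminant of a binary quadratic form over the base. The form then represents a polynomial of degree at most one.

\subsection*{Outline}
Definitions and arithmetic criteria for density are collected in \S\ref{sec:background}. Theorem~\ref{thm:ruled} is proved in \S\ref{sec:ruled}. Pairs with $K_X+B\equiv0$ are studied in \S\ref{sec:CY}, which ends with the proofs of Theorems~\ref{thm:complement}, \ref{thm:fano} and \ref{thm:affine}.

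\subsection*{Notation}
Varieties are defined over $k=\overline{\QQ}\subset\mathbb{C}$. The letter $K$ denotes a number field and $S$ a finite set of its places containing the Archimedean ones. The rings of $S$-integers and of $v$-adic integers are $\sO_S$ and $\sO_v$. For singularities of pairs and adjunction we follow \cite{KM98}, \cite{Kol13}, and for the minimal model program and abundance on surfaces \cite{Fuj12}. Recall that klt surfaces are $\QQ$-factorial, and that a surface carrying a klt log Fano pair is rational.

\section{Darmon points and fibrations}\label{sec:background}

\begin{definition}\label{def:orbifold}
An \emph{orbifold surface} is a normal projective surface $X$ with a divisor $\Delta$ as in \eqref{eqn:Delta}, the $D_i$ being distinct prime divisors, such that $U=X\setminus\lfloor\Delta\rfloor$ is smooth and $\Delta|_U$ has strict normal crossings support.
\end{definition}

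\subsection{Darmon points}
Choose a separated finite type model $\mathcal U$ of $U$ over some $\sO_S$ on which each $D_i\cap U$ extends to an effective Cartier divisor $\mathcal D_i$.

\begin{definition}
A \emph{Darmon point} is a point $x\in\mathcal U(\sO_S)$, generically off the $D_i$, such that the valuation of $x^*\mathcal D_i$ at every $v\notin S$ is divisible by $\omega_i$ for all finite weights $\omega_i$. We call $(X,\Delta)$ \emph{dense} if these points are Zariski dense for some $K$ and $S$.
\end{definition}

Two models agree once $K$ and $S$ are enlarged, so density depends only on $(U,\Delta|_U)$. We use the same word for a smooth surface without weights, whose Darmon points are its integral points.

\begin{lemma}\label{lem:image}
Let $f:U'\to U$ be a dominant morphism, and write $f^*D_i=\sum_\Gamma e_{i\Gamma}\Gamma$. Suppose that $U'$ has weights $\omega'_\Gamma$ with $\omega_i\mid e_{i\Gamma}\omega'_\Gamma$ for all $\Gamma$ and all finite $\omega_i$. If $U'$ is dense for these weights, then $(X,\Delta)$ is dense.
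\end{lemma}

\begin{proof}
The equalities of divisors hold on models once $S$ is large. Hence $f$ sends Darmon points outside $\bigcup_i f^{-1}(D_i)$ to Darmon points.
\end{proof}

\subsection{Criteria for density}

\begin{lemma}\label{lem:additive}
Let $C$ be $\Gm$ or an elliptic curve. Let $V\to C$ be a smooth surjective morphism whose generic fibre is $\Aff^1$ or $\PP^1$ over $k(C)$. Then $V$ is dense.
\end{lemma}

\begin{proof}
At each $c\in C$ the formal sections are a non-empty open subset of the generic fibre over the completion of $k(C)$. By weak approximation some rational section is regular at $c$. So $C$ is covered by finitely many open sets over which $V$ has a section. Moreover, $V$ contains $\Aff^1\times C_0$ as an open subset over some dense open $C_0\subset C$.

Spread all of this out over $\sO_S$, in such a way that the open sets cover the model $\mathcal C$ and $\mathcal C(\sO_S)$ is infinite. Let $t\in\mathcal C(\sO_S)\cap C_0(K)$. For $v\notin S$, the points of $K_v=\Aff^1(K_v)\times\{t\}$ which are $v$-integral on $V$ form an open set. It is non-empty thanks to the sections, and it contains $\sO_v$ for almost all $v$. Strong approximation gives infinitely many $S$-integral points above $t$. As there are infinitely many $t$, the lemma follows.
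\end{proof}

Part (i) of the next lemma is the argument of \cite{Beu95} and \cite{HT01}.

\begin{lemma}\label{lem:units}
A smooth surface $W$ is dense in each of the following cases.
\begin{enumerate}[label=\emph{(\roman*)}]
 \item There is a morphism from $W$ to a curve with general fibre $\Gm$, and a morphism $\sigma:\Gm\to W$ whose image is not contained in a fibre.
 \item $W$ is a $\Gm$-torsor over an elliptic curve.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), spread out over $\sO_S$ with $K\supset\QQ(\zeta_8)$. The integral points $x=\sigma(u)$, $u\in\sO_K^\times$, lie in infinitely many fibres. With finitely many exceptions, the fibre through $x$ is a one-dimensional $K$-torus $T$ with identity $x$. The field $K$ is totally imaginary of degree at least $4$, so arithmetic subgroups of $T(K)$ are infinite by Dirichlet's unit theorem. The elements of such a subgroup are $v$-integral on $W$ outside a fixed finite set of places. At each remaining $v\notin S$ integrality holds on a neighbourhood of $x$. Therefore a subgroup of finite index consists of $S$-integral points.

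For (ii), arrange that the elliptic curve has good reduction outside $S$ and positive rank over $K$, and that $\sO_S$ is principal with infinitely many units. The torsor is then trivial over each of the infinitely many $\sO_S$-points of the base.
\end{proof}

\subsection{The orbifold base}

\begin{lemma}\label{lem:base-cover}
Let $\pi:X\to C$ be a ruling with $\chi(\pi)\ge0$, and let $C_{\mathrm{fin}}=\{c:n_c<\infty\}$.
\begin{enumerate}[label=\emph{(\roman*)}]
 \item If at least three $n_c$ exceed $1$, or if those exceeding $1$ are $(2,2)$, then $C_{\mathrm{fin}}$ has a finite cover with ramification index exactly $n_c$ at all points above each $c$.
 \item In all cases there is a non-constant morphism $C'\to C_{\mathrm{fin}}$, with $C'$ equal to $\Gm$ or an elliptic curve, whose ramification indices above each $c$ are divisible by $n_c$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i) we have $C=\PP^1$, and the covers are the classical quotient maps. Their source is $\PP^1$ for $(2,2)$, $(2,2,n)$, $(2,3,3)$, $(2,3,4)$ and $(2,3,5)$. It is $\Gm$ for $(2,2,\infty)$, and an elliptic curve for $(2,3,6)$, $(2,4,4)$, $(3,3,3)$ and $(2,2,2,2)$. This gives (ii) in these cases, after restricting from $\PP^1$ to $\Gm$. Otherwise $C$ is elliptic with all $n_c=1$, or $C$ contains a copy of $\Gm$ on which all $n_c=1$.
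\end{proof}

\begin{lemma}\label{lem:cbf}
Let $\pi:X\to C$ be a ruling, and let $B\ge\Delta$ be such that $(X,B)$ is log canonical and $K_X+B\equiv0$. Let $\theta_c$ be the largest $\theta$ for which $(X,B+\theta\pi^*c)$ is log canonical. Then
\begin{equation}\label{eqn:cbf}
 \sum_{c\in C}(1-\theta_c)\le2-2g(C)\qquad\text{and}\qquad 0\le\theta_c\le\frac1{n_c}.
\end{equation}
In particular, $\chi(\pi)\ge0$.
\end{lemma}

\begin{proof}
By abundance $K_X+B\sim_\QQ0$. The canonical bundle formula \cite[Thm.~8.3.7]{Kol07} states that $K_X+B\sim_\QQ\pi^*(K_C+\sum_c(1-\theta_c)c+M)$ with $\deg M\ge0$, which gives the first inequality. The second holds because $1-1/\omega_\Gamma+\theta_cm_\Gamma\le1$ for each component $\Gamma$ above $c$.
\end{proof}

\section{Ruled orbifold surfaces}\label{sec:ruled}
A cover of the generic fibre removes the horizontal weights, but it may create many multiple fibres. The next proposition shows that this can be avoided.

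\begin{proposition}\label{prop:cover}
Under the hypotheses of Theorem~\ref{thm:ruled} there are a fibration $V\to C'$ as in Lemma~\ref{lem:additive} and a dominant morphism $f:V\to U$ such that $f^*D_i$ is divisible by $\omega_i$ for every finite $\omega_i$.
\end{proposition}

\begin{proof}
Let $H$ be the union of the horizontal $D_i$, and put $F^\circ=F\setminus H$. Since $\Delta\cdot F<2$, the set $F\cap H$ has at most three points, and at most one of them has infinite weight. If it is a single point of finite weight, we give weight $\infty$ to a further section of $\pi$. This shrinks $U$ and preserves the hypotheses.

Define a finite quotient $G$ of $\pi_1(F^\circ)$ as follows. If $F\cap H$ has at most one point, $G$ is trivial. If it has two, $G$ is cyclic of order the least common multiple of their finite weights. If it has three, their weights form a spherical triple and $G$ is the corresponding triangle group. In each case the associated cover of $F$ has genus zero. Its ramification indices are divisible by the finite weights, and a point of infinite weight has a single preimage.

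Take $\varphi:C'\to C$ as in Lemma~\ref{lem:base-cover}(ii), and let $\pi':X'\to C'$ be the normalisation of $X\times_CC'$. For $c\in C_{\mathrm{fin}}$ choose a component $\Gamma_c$ with $m_{\Gamma_c}\omega_{\Gamma_c}=n_c$. Let $U^*$ be obtained from $U$ by deleting all fibre components other than the $\Gamma_c$. As $m_{\Gamma_c}$ divides the ramification indices of $\varphi$ above $c$, the morphism $\pi'$ is smooth above a general point of $\Gamma_c$.

Choose points $c_1,\dots,c_r\in C'$, with $r\ge1$, such that over $C_0=C'\setminus\{c_1,\dots,c_r\}$ the surface $X'$ is a $\PP^1$-bundle, the reduced preimage of $H$ is \'etale, and its complement $X_0$ maps to $U^*$. Then $X_0\to C_0$ is a topological fibre bundle and $\pi_2(C_0)=0$. Monodromy preserves the weights of the punctures, so the kernel of $\pi_1(F^\circ)\to G$ is normal in $\pi_1(X_0)$. Dividing by it gives an extension
\begin{equation}\label{eqn:extension}
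 1\longrightarrow G\longrightarrow\Pi\longrightarrow\pi_1(C_0)\longrightarrow1.
\end{equation}
For each $j$ pick a point $x_j$ above $c_j$ at which $\pi'$ is smooth and whose image lies in $U^*\setminus H$. Pick also a holomorphic section $\sigma_j$ through $x_j$ over a small disc. If $\gamma_j\in\pi_1(C_0)$ is a loop around $c_j$, it has a lift $\tilde\gamma_j\in\Pi$ in the conjugacy class of the boundary of $\sigma_j$.

We claim that, after an \'etale base change of $C'$, there is a splitting of \eqref{eqn:extension} whose image meets each of these conjugacy classes. If $C'=\Gm$, the $\gamma_j$ may be taken to be part of a free basis, and the claim is clear. If $C'$ is elliptic, write
\[
 \pi_1(C_0)=\langle\alpha,\beta,\gamma_1,\dots,\gamma_r\mid\beta\alpha\beta^{-1}=\gamma_1\cdots\gamma_r\alpha\rangle
\]
and choose any lifts $\tilde\alpha,\tilde\beta$. The elements $u=\tilde\beta\tilde\alpha\tilde\beta^{-1}$ and $w=\tilde\gamma_1\cdots\tilde\gamma_r\tilde\alpha$ have the same image, so $w^nu^{-n}\in G$ for all $n$. Two of these elements coincide, whence $w^N=u^N$ for some $N\ge1$. Consider the cyclic \'etale cover of $C'$ given by $\alpha\mapsto1$ and $\beta,\gamma_j\mapsto0$ in $\ZZ/N\ZZ$. The fundamental group of the preimage of $C_0$ is generated by $\alpha^N$, $\beta$ and the loops $\alpha^i\gamma_j\alpha^{-i}$, $0\le i<N$, around its punctures. Its only relation is
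\[
 \beta\alpha^N\beta^{-1}=\Bigl(\prod_{i=0}^{N-1}\alpha^i\gamma_1\cdots\gamma_r\alpha^{-i}\Bigr)\alpha^N.
\]
For the chosen lifts this relation reads $u^N=w^N$. They therefore define a splitting, and the elements $\tilde\alpha^i\tilde\gamma_j\tilde\alpha^{-i}$ represent the boundaries of the pulled back discs. This proves the claim, and we replace $C'$ by this cover.

The image of the splitting has index $|G|$ in $\Pi$. By the Riemann existence theorem it defines a finite \'etale cover of $X_0$ over $k$, which restricts to the connected $G$-cover on each fibre. Let $Y\to X'$ be the normalisation in this cover. By Tsen's theorem the generic fibre of $Y\to C'$ is $\PP^1$.

By the claim, $\sigma_j$ lifts to $Y$ over the punctured disc, and hence over the whole disc because $Y\to X'$ is finite. Let $y_j$ be the centre of the lift. Near $x_j$ the cover can ramify only along the smooth fibre $t=0$, where $t$ is a parameter at $c_j$. So near $y_j$ it is given by extracting a root $t^{1/e}$. The existence of a section forces $e=1$. Thus $Y\to C'$ is smooth at $y_j$.

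Let $V\subset Y$ be the set of points above $U^*$ at which $Y\to C'$ is smooth. We have shown that $V\to C'$ is surjective, and its generic fibre is $\PP^1$ with at most one rational point removed. The horizontal $D_i$ pull back to multiples of $\omega_i$ by the choice of $G$. A fibre component of $V$ above $c'\in C'$ is reduced. With $c=\varphi(c')$, it therefore occurs in the pullback of $\Gamma_c$ with multiplicity $e_{c'}/m_{\Gamma_c}$, where $e_{c'}$ is the ramification index of $\varphi$. This is divisible by $\omega_{\Gamma_c}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
Combine Proposition~\ref{prop:cover} with Lemmas~\ref{lem:additive} and \ref{lem:image}.
\end{proof}

\section{Density on log Calabi--Yau pairs}\label{sec:CY}

\begin{definition}
A \emph{triple} $(X,\Delta,B)$ consists of a $\QQ$-factorial orbifold surface with $D=\lfloor\Delta\rfloor\ne0$ and a divisor $B\ge\Delta$, such that $K_X+B\equiv0$, the pair $(X,B)$ is log canonical, and $(U,B|_U)$ is klt. It is \emph{dense} if $(X,\Delta)$ is.
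\end{definition}

Every divisor of log discrepancy zero over a triple has its centre in $D$. Hence $(X,B-\varepsilon D)$ is klt for $0<\varepsilon\le1$, and so is $X$.

\subsection*{Contractions and covers}
The following minimal model program only contracts curves into $D$. It thus creates no singular points in $U$ and no isolated points to be avoided.

\begin{lemma}\label{lem:mmp}
Every triple has a birational contraction to a triple, whose surface $U$ is an open subset of the original one, and which has either Picard rank one or a ruling with $D\cdot F>0$. If a ruling with $D\cdot F>0$ is given, one can instead contract over its base so that all fibres become irreducible.
\end{lemma}

\begin{proof}
Run the minimal model program for $K_X+B-\varepsilon D\equiv-\varepsilon D$, absolutely or over the base. A contracted curve $E$ has $E^2<0$ and $D\cdot E>0$, so it meets a component of $D$ other than $E$. Its image therefore lies on the pushforward of $D$, which is non-zero, and $U$ is replaced by $U\setminus E$. The contraction is crepant for $K_X+B$, so the result is a triple. Since $-\varepsilon D$ never becomes nef, or relatively nef, the program ends with a Mori fibre space on which $D$ is relatively ample.
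\end{proof}

\begin{lemma}\label{lem:covers}
Let $(X,\Delta,B)$ be a triple, and let $U'\to U$ be a finite surjective morphism from a smooth connected surface, \'etale off $\Delta$. Suppose that the preimage of $\Delta$ has strict normal crossings support, and that each ramification index $e$ above $D_i$ divides $\omega_i$. Then $U'$, with the weights $\omega_i/e$, comes from a triple on the normalisation $X'$ of $X$ in $U'$. If that triple is dense, so is $(X,\Delta,B)$.
\end{lemma}

\begin{proof}
Define $K_{X'}+B'$ as the pullback of $K_X+B$. A coefficient $b$ becomes $1-e(1-b)$. This equals $1$ above $D$ and is at least $1-e/\omega_i$ above the other $D_i$. The log canonical and klt conditions are preserved by \cite[Prop.~5.20]{KM98}. Applied to $B-\varepsilon D$ with $\varepsilon$ small, the same result shows that $X'$ carries a klt pair, so it is $\QQ$-factorial. The last statement is Lemma~\ref{lem:image}.
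\end{proof}

\subsection*{Binary quadratic forms}
Let $R$ be $k[t]$ or $k[t,t^{-1}]$. For a primitive binary quadratic form $q$ over $R$ of discriminant $\delta\ne0$, put $W_q=\PP^1_R\setminus\{q=0\}$. Zeros in $\Spec R$ are counted with multiplicity.

\begin{lemma}\label{lem:forms}
The surface $W_q$ is dense if $R=k[t]$ and $\delta$ has at most three zeros, or if $R=k[t,t^{-1}]$ and $\delta$ has at most one zero.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:units}(i) it suffices to find a section over a copy of $\Gm$ in $\Spec R$.

Let $R=k[t]$, and let $\alpha$ have least degree among the non-zero values of $q$ at primitive vectors. After a change of basis, $q=\alpha x_1^2+\beta x_1x_2+\gamma x_2^2$ with $\deg\beta<\deg\alpha$. If $\gamma\ne0$, then $2\deg\alpha\le\deg\alpha\gamma=\deg\delta\le3$. If $\gamma=0$, then $\beta$ is coprime to $\alpha$ and has degree at most one, so some $q(1,x_2)=\alpha+\beta x_2$ is a non-zero constant. In both cases $\deg\alpha\le1$, and $(1:0)$ is a section away from at most one point.

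Let $R=k[t,t^{-1}]$. Then $\Spec R[\sqrt\delta]$ is a disjoint union of smooth affine rational curves, so its Picard group is trivial. The form $q$ makes $R^2$ an invertible $R[\sqrt\delta]$-module with $q(\lambda x)=N(\lambda)q(x)$. If $x$ generates this module, then $q(x)$ divides every value of $q$ and is a unit. So $x$ gives a section.
\end{proof}

\begin{lemma}\label{lem:double}
Let $h=a_2y^2+a_1y+a_0\in R[y]$ be primitive, with $a_2\ne0$ and $a_1^2\ne4a_0a_2$. There are a primitive form $q$ with $\delta\in a_2R^\times$ and regular functions $y,z$ on $W_q$ such that $z^2=h(y)$ and $y:W_q\to\Aff^1_R$ is dominant.
\end{lemma}

\begin{proof}
The surface $z^2=h(y)$ has non-empty reduced fibres over $\Spec R$. Choose a component of each. By Tsen's theorem its generic fibre is $\PP^1_{k(t)}$ minus a divisor of degree two. In a smooth projective ruled model, a fibre can be contracted onto any given component of multiplicity one. Our surface is therefore birational over $R$ to a $\PP^1$-bundle whose fibres correspond to the chosen components. This bundle is $\PP^1_R$, as $R$ is principal. Let $q$ be a primitive form defining the missing divisor. The functions $y,z$ are regular in codimension one on $W_q$, and hence regular.

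The relative differentials $dy/z$ and $(x_1dx_2-x_2dx_1)/q$ have the same divisor on the projective generic fibre. Both are generators at the generic point of each closed fibre of $W_q$. So their ratio lies in $R^\times$. Their residues are $\pm a_2^{-1/2}$ and $\pm\delta^{-1/2}$, which gives $\delta\in a_2R^\times$.
\end{proof}

\subsection*{Density of triples}

\begin{proposition}\label{prop:fibred}
A triple with a ruling $\pi:X\to C$ such that $D\cdot F>0$ is dense.
\end{proposition}

\begin{proof}
We have $\Delta\cdot F\le B\cdot F=2$. If the inequality is strict, we conclude by Lemma~\ref{lem:cbf} and Theorem~\ref{thm:ruled}. Otherwise the horizontal part of $\Delta$ is of one of two types:
\begin{enumerate}[label=(\alph*)]
 \item a reduced divisor $H$ with $H\cdot F=2$;
 \item $H+\frac12Z$, where $H$ is a section and $Z$ is reduced with $Z\cdot F=2$.
\end{enumerate}

By Lemma~\ref{lem:mmp} we may assume that all fibres are irreducible. Let $\Sigma=\{c:n_c>1\}$, and recall that $\chi(\pi)\ge0$ by Lemma~\ref{lem:cbf}. If Lemma~\ref{lem:base-cover}(i) applies, we make that base change and normalise. Near a point of $U$ on a fibre of multiplicity $m$ and weight $\omega$, a parameter of $C$ is a unit times $\xi^m$, where $\xi$ is a reduced equation of the fibre. The cover thus extracts $\xi^{1/\omega}$ \'etale locally, and Lemma~\ref{lem:covers} applies. All new fibre components above $C_{\mathrm{fin}}$ are reduced of weight one. After using Lemma~\ref{lem:mmp} again we are, by Lemma~\ref{lem:cbf}, in the following situation. The fibres are irreducible, and either $C$ is elliptic with $\Sigma=\emptyset$, or $C=\PP^1$ with $|\Sigma|\le2$ and the $n_c$, $c\in\Sigma$, are not $(2,2)$.

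Over $C\setminus\Sigma$ the fibres are integral of arithmetic genus zero. So there $X$ is a $\PP^1$-bundle, and $\Delta$ has no vertical part. For $c\notin\Sigma$ let $r_c$ be the order at $c$ of the discriminant of $H$ in type (a), and the intersection number of $H$ and $Z$ above $c$ in type (b). We claim that
\[
 \theta_c\le1-r_c/2.
\]
Assume that $r_c\ge1$, and let $t$ be a parameter at $c$. In type (a), $H$ is locally $y^2=ut^{r_c}$ with $u$ a unit. The monomial valuation with weights $(2,r_c)$ on $(t,y)$ gives $2+r_c-2r_c-2\theta_c\ge0$. In type (b), write $H=\{x=0\}$ and $Z=\{a_2+a_1x+a_0x^2=0\}$, so that $a_2$ has order $r_c$. The weights $(1,r_c)$ on $(t,x)$ give $1+r_c-r_c-r_c/2-\theta_c\ge0$. This proves the claim. With $r=\sum_{c\notin\Sigma}r_c$, it follows from \eqref{eqn:cbf} that
\begin{equation}\label{eqn:budget}
 \frac r2+\sum_{c\in\Sigma}\Bigl(1-\frac1{n_c}\Bigr)\le2-2g(C).
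\end{equation}

Suppose that $C$ is elliptic, so that $r=0$. In type (a), $H$ splits into two disjoint sections after an \'etale base change, and $U$ becomes a $\Gm$-torsor. In type (b), $Z$ is disjoint from $H$. Completing the square identifies $U$ with a line bundle $L$ in which $Z=\{y^2=s\}$, for a non-zero section $s$ of $L^{\otimes2}$. The map from the complement of the zero section to $L$ given by $y=(\xi+s/\xi)/2$ satisfies $y^2-s=(\xi-s/\xi)^2/4$. In both types Lemmas~\ref{lem:units}(ii) and \ref{lem:image} apply.

Suppose that $C=\PP^1$. If $|\Sigma|=2$, the sum in \eqref{eqn:budget} is at least $\frac12+\frac23$, so $r\le1$. We then take $\Spec R=C\setminus\Sigma$. If $|\Sigma|=1$, then $r\le3$ and we do the same. If $\Sigma=\emptyset$, then $r\le4$, and we obtain $\Spec R$ by deleting a point with $r_c$ maximal. Thus the $r_c$ sum to at most $1$ over $\Spec R$ if $R=k[t,t^{-1}]$, and to at most $3$ if $R=k[t]$. The bundle is trivial over $R$. In type (a), the part of $U$ above $\Spec R$ is a surface $W_q$ as in Lemma~\ref{lem:forms}. In type (b) it is $\Aff^1_R$ with $Z=\{h=0\}$, and Lemma~\ref{lem:double} gives a dominant morphism from such a $W_q$ which pulls $Z$ back to an even divisor. Lemma~\ref{lem:image} finishes the proof.
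\end{proof}

\begin{proposition}\label{prop:triples}
Every triple is dense.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mmp} and Proposition~\ref{prop:fibred} we may assume that $X$ has Picard rank one. Then $D$ and $-K_X\equiv B$ are ample. Hence $X$ is rational, $U$ is affine and $\Pic U$ is finite. On a finite \'etale cover of $U$ each $D_i$ of finite weight becomes the divisor of a function $f_i$. Adjoin all the roots $f_i^{1/\omega_i}$ and take a connected component. It is smooth by the normal crossings condition, and all its weights are one. By Lemma~\ref{lem:covers}, followed again by Lemma~\ref{lem:mmp} and Proposition~\ref{prop:fibred}, we are reduced to Picard rank one with $\Delta=D$. Now $-(K_X+D)\equiv B-D$ is numerically trivial or ample.

Assume first that $K_X+D\equiv0$, so that $B=D$. This divisor is torsion, and its index one cover is \'etale over $U$. Passing to that cover, we have $K_X+D\sim0$. All singular points of $X$ lie on $D$. The crepant pullback of $D$ to the minimal resolution therefore has positive integer coefficients along all exceptional curves, and it is reduced because the pair is log canonical. We may thus assume that $X$ is smooth, without changing $U$. As $K_X\sim-D$, the surface $X$ has a ruling or is $\PP^2$. In the second case $D$ is a cubic with at worst nodes. If it has a node, we blow the node up and add the exceptional curve to $D$. If it is smooth, we pass to the cyclic triple cover branched along it, which is a smooth cubic surface. In every case we reach a triple with a ruling and $D\cdot F=2$, and Proposition~\ref{prop:fibred} applies.

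Assume now that $-(K_X+D)$ is ample. Then $U$ is a smooth affine surface of logarithmic Kodaira dimension $-\infty$. By the theorem of Miyanishi, Sugie and Fujita \cite{MS80}, \cite{Miy01}, such a surface has a surjective morphism $\pi:U\to C_0$ to a smooth curve with general fibre $\Aff^1$. A rational function with vertical divisor comes from $C_0$. The finiteness of $\Pic U$ therefore forces $C_0$ to be affine and all fibres to be irreducible. As $U$ is rational, $C_0\subset\Aff^1$. Extend $\pi$ to a ruling of a smooth completion of $U$, giving the boundary infinite weight. By Theorem~\ref{thm:ruled} it remains to show that $\chi(\pi)\ge0$.

Let $C_1\to C_0$ be obtained by adjoining $(t-c)^{1/n_c}$ for all $c\in C_0$. The Euler characteristic of $C_1$ is a positive multiple of $\chi(\pi)$. The normalised base change $U_1\to U$ is \'etale. Its completion $(X_1,D^{(1)})$ from Lemma~\ref{lem:covers} is log canonical, $-(K_{X_1}+D^{(1)})$ is ample, and $D^{(1)}$ is connected. Since $X_1$ is klt, it is rational, and so is $C_1$. For a component $E$ of $D^{(1)}$ with normalisation $E^\nu$, adjunction gives
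\[
 \deg(K_{E^\nu}+\operatorname{Diff})=(K_{X_1}+D^{(1)})\cdot E<0.
\]
The different is effective, with coefficient one above each point where $E$ meets another component. So $E$ has at most one such point. At most two components pass through a point of a log canonical surface pair, and thus $D^{(1)}$ has at most two components. No non-zero effective divisor on $X_1$ is principal, so $\sO(U_1)^\times/k^\times$ has rank at most one. Hence $C_1$ has at most two punctures, and $\chi(\pi)\ge0$.
\end{proof}

We can now deduce the remaining results of the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:complement}]
Take a $\QQ$-factorial dlt modification $(X',B')\to(X,B)$ \cite[Thm.~1.34]{Kol13}. It is crepant, and all its exceptional curves have coefficient one in $B'$. Since $(X,B)$ is not klt, $\lfloor B'\rfloor\ne0$. Give the components of $\lfloor B'\rfloor$ infinite weight, and keep the weights of the other strict transforms. This is a triple, and $X'\setminus\lfloor B'\rfloor$ is an open subset of $U$. Apply Proposition~\ref{prop:triples} and Lemma~\ref{lem:image}.
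\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fano}]
Let $B=\Delta+A/N$, where $N$ is large and divisible and $A\in|-N(K_X+\Delta)|$ is general. Then $(X,B)$ is log canonical and $K_X+B\equiv0$. If some weight is infinite, Theorem~\ref{thm:complement} applies. So let all weights be finite. The surface $X$ is rational. If $X\not\cong\PP^2$, it has a ruling, and we conclude by Lemma~\ref{lem:cbf} and Theorem~\ref{thm:ruled}.

Let $X=\PP^2$. Suppose that a prime $\ell$ divides both $\omega_i$ and $\deg D_i$. Take the cyclic cover of degree $\ell$ branched along $D_i$, give the ramification curve weight $\omega_i/\ell$ and pull back the other weights. This is a smooth Fano orbifold. The pullback of a line has self-intersection $\ell$, which is not a square, so the cover is not $\PP^2$. It is therefore dense, and so is $(X,\Delta)$. From now on $\omega_i$ and $\deg D_i$ are coprime.

Theorem~\ref{thm:complement} applies as soon as there is a strict normal crossings boundary $\Delta^+\ge\Delta$ of degree at most $3$ with a coefficient equal to one. Indeed, one obtains $B$ by adding general lines with small coefficients. The support of $\Delta$ has degree $d\le5$. If $d\le3$, we take the support itself as $\Delta^+$.

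Let $d=4$, with signature $(a,b,c,e)$. Outside case (iii) we have $\frac1a+\frac1b+\frac1c\ge1$. If a line has weight $e$, we raise its coefficient to one. Otherwise $c=e$. For the signature $(2,2,e,e)$ we add a general line if $e=2$, and we raise the coefficient of the conic of weight $e$ to one if $e>2$. The signatures left are $(2,4,4,4)$, $(3,3,3,3)$ and $(2,3,e,e)$ with $3\le e\le6$. In the last of these the curve of weight $e$ is a cubic for $e=3$ and a conic otherwise, so coprimality forces $e=5$. This is case (ii).

Let $d=5$. The Fano condition leaves $(2,2,2,2,e)$, and $(2,2,2,3,e)$ with $3\le e\le5$. In the first signature, if a line has weight $e$ we raise its coefficient to one. If not, then $e=2$ and no component is a line. Coprimality excludes a conic, so $\Delta$ is irreducible. What remains is case (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:affine}]
Let $\mu:(X,\Delta)\to(X',\Delta')$ be the result of a $(K_X+\Delta)$-minimal model program. Since $U$ is affine, $\lfloor\Delta\rfloor$ is connected, meets every complete curve and is not entirely contracted. Hence all exceptional curves map into $\lfloor\Delta'\rfloor\ne0$, and $X'\setminus\lfloor\Delta'\rfloor$ is an open subset of $U$.

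If $\kappa(K_X+\Delta)=0$, then $K_{X'}+\Delta'\equiv0$ by abundance, and Theorem~\ref{thm:complement} applies with $B=\Delta'$. If $\kappa(K_X+\Delta)=-\infty$, there are two possibilities. Either $-(K_{X'}+\Delta')$ is ample, and Theorem~\ref{thm:complement} applies with $B$ chosen as in the previous proof. Or $X'$, and hence $X$, has a ruling $\pi$ with $(K_X+\Delta)\cdot F<0$. Then $\chi(\pi)\ge0$ on $X$ because $(X,\Delta)$ is special, and Theorem~\ref{thm:ruled} applies.
\end{proof}

\begin{thebibliography}{PSTVA21}

\bibitem[Beu95]{Beu95} F.~Beukers, \emph{Ternary form equations}, J. Number Theory \textbf{54} (1995), 113--133.

\bibitem[Beu98]{Beu98} F.~Beukers, \emph{The Diophantine equation $Ax^p+By^q=Cz^r$}, Duke Math. J. \textbf{91} (1998), 61--88.

\bibitem[Cam11]{Cam11} F.~Campana, \emph{Orbifoldes g\'eom\'etriques sp\'eciales et classification bim\'eromorphe des vari\'et\'es k\"ahl\'eriennes compactes}, J. Inst. Math. Jussieu \textbf{10} (2011), 809--934.

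\bibitem[Coc23]{Coc23} S.~Coccia, \emph{A Hilbert irreducibility theorem for integral points on del Pezzo surfaces}, Int. Math. Res. Not.; arXiv:2303.00099.

\bibitem[DG95]{DG95} H.~Darmon and A.~Granville, \emph{On the equations $z^m=F(x,y)$ and $Ax^p+By^q=Cz^r$}, Bull. London Math. Soc. \textbf{27} (1995), 513--543.

\bibitem[Fuj12]{Fuj12} O.~Fujino, \emph{Minimal model theory for log surfaces}, Publ. Res. Inst. Math. Sci. \textbf{48} (2012), 339--371.

\bibitem[HT01]{HT01} B.~Hassett and Y.~Tschinkel, \emph{Density of integral points on algebraic varieties}, Rational points on algebraic varieties, Progr. Math. 199, Birkh\"auser, 2001; numbering as in arXiv:math/0003062.

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[Kol07]{Kol07} J.~Koll\'ar, \emph{Kodaira's canonical bundle formula and adjunction}, Flips for 3-folds and 4-folds, Oxford Univ. Press, 2007, 134--162.

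\bibitem[Kol13]{Kol13} J.~Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem[LT26]{LT26} B.~Lehmann and S.~Tanimoto, \emph{Fano orbifolds admit free Campana curves}, arXiv:2609.37513.

\bibitem[LY19]{LY19} A.~Levin and Y.~Yasufuku, \emph{Integral points and orbits of endomorphisms on the projective plane}, Trans. Amer. Math. Soc. \textbf{371} (2019), 971--1002.

\bibitem[Miy01]{Miy01} M.~Miyanishi, \emph{Open algebraic surfaces}, CRM Monograph Series 12, Amer. Math. Soc., 2001.

\bibitem[Moe24]{Moe24} B.~Moerman, \emph{Generalized Campana points and adelic approximation on toric varieties}, arXiv:2407.03048.

\bibitem[MS80]{MS80} M.~Miyanishi and T.~Sugie, \emph{Affine surfaces containing cylinderlike open sets}, J. Math. Kyoto Univ. \textbf{20} (1980), 11--42.

\bibitem[NS24]{NS24} M.~Nakahara and S.~Streeter, \emph{Weak approximation and the Hilbert property for Campana points}, Michigan Math. J. \textbf{74} (2024).

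\bibitem[PSTVA21]{PSTVA21} M.~Pieropan, A.~Smeets, S.~Tanimoto and A.~V\'arilly-Alvarado, \emph{Campana points of bounded height on vector group compactifications}, Proc. Lond. Math. Soc. \textbf{123} (2021), 57--101.

\bibitem[Wei26]{Wei26} D.~Wei, \emph{Weak approximation for Campana points on projective spaces}, arXiv:2610.05032.

\end{thebibliography}
\end{document}
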